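\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{geometry,enumerate,hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\Ar}{\mathcal A_{\mathrm r}}
\newcommand{\e}{\mathbf e}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Uniqueness and spherical symmetry of skyrmions\\ in three and higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a rearrangement inequality for maps from $\R^n$ to $\Sp^n$, $n\ge3$. Every map of non-zero degree can be replaced by a hedgehog of degree one without increasing any energy that is convex, increasing and isotropic in the strain tensor. The degree provides a sphere on which the map has mean zero, and the hedgehog is built from the means over the concentric spheres. As a consequence, for every $p>n$ the energy $\int|\nabla u|^2+|\nabla u|^p$ has a unique topologically non-trivial minimizer up to rigid motions, and this minimizer is a hedgehog. We obtain the same conclusion for the three-dimensional Skyrme energy with a sufficiently large symmetric quartic term. The case in which that term is absent is not settled here.
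\end{abstract}

\tableofcontents

\section{Introduction}

Topological solitons are localized field configurations that owe their stability to an integer invariant. They serve as models of particles and defects in many parts of physics \cite{MS}. The simplest soliton of a given theory is usually computed by assuming as much symmetry as possible and solving an ordinary differential equation. To justify this procedure, one has to show that no asymmetric configuration has less energy. For scalar fields, rearrangement inequalities often provide the answer. For fields with values in a sphere, the classical rearrangements respect neither the pointwise constraint nor the degree.

The best known instance of this problem concerns Skyrme's model of the nucleon \cite{Sk}. Its fields are maps $u:\R^3\to\Sp^3$ that tend to the north pole $\e$ at infinity. There are two isotropic quartic invariants of the gradient of such a map, and including both, together with a pion mass $m$, gives the energy
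\begin{align}\label{eq:Sk}
 \mathcal E_{\gamma,m}(u)=\int_{\R^3}\Big(|\nabla u|^2+\sum_{i<j}|\partial_iu\wedge\partial_ju|^2+\gamma|\nabla u|^4+m^2|u-\e|^2\Big)\dd x .
\end{align}
The second term is the Skyrme term, and the third is known as the symmetric quartic term (see, e.g., \cite{DGH}). Skyrme took $\gamma=m=0$ and proposed to describe the soliton of degree one by a \emph{hedgehog},
\begin{align}\label{eq:hedgehog}
 u_\theta(x)=\Big(\frac{x}{|x|}\sin\theta(|x|),\ \cos\theta(|x|)\Big),\qquad \theta(0)=\pi,\quad\theta(\infty)=0 .
\end{align}
For his model it is known that a minimizer of degree one exists \cite{Est,LY}, and that the hedgehog solution of degree one is unique \cite{MT} and linearly stable under symmetric perturbations \cite{CDSS}. Whether the two coincide is a long-standing question, see \cite{Lieb,MS}.

For planar magnetic skyrmions, the corresponding question was recently answered by Di Fratta, Muratov, Simon and Slastikov \cite{DMSS} and, in the presence of an applied field, by Duan \cite{Duan} and Li \cite{Li}. These authors calibrate the energy by null Lagrangians, and \cite{DMSS} puts this forward as an approach to other vectorial problems with topological constraints. Their construction is adapted to the Dzyaloshinskii--Moriya interaction, which ties the rotations of the target to those of the domain. In \eqref{eq:Sk} the two can be rotated independently. Symmetry is also known for Ginzburg--Landau vortices \cite{Mir,INSZ,CLWY,IN}, where the orientation is fixed by the boundary data or by the behavior at infinity, and for Skyrme and Faddeev energies on small three-spheres \cite{Man,Loss,WZ}, where the minimizer is a homogeneous map. For maps $\R^n\to\Sp^n$ with $n\ge3$, the published results that we know of concern models tuned so that a topological lower bound is attained, such as \cite{ASW,Har}.

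The aim of this paper is to prove symmetry and uniqueness on $\R^n$ without any such tuning. We begin with the energy
\begin{align}\label{eq:E}
 E(u)=\int_{\R^n}\big(|\nabla u|^2+|\nabla u|^p\big)\dd x,\qquad u:\R^n\to\Sp^n,
\end{align}
where $p>n$ is the condition under which the second term prevents collapse by scaling.

\begin{theorem}\label{thm:main}
Let $n\ge3$ and $p>n$. Then $E$ attains its minimum among all continuous maps $u:\R^n\to\Sp^n$ with $u(\infty)=\e$ and $\deg u\ne0$. The minimizers are exactly the maps
\[
 x\mapsto u_{\theta_*}(R(x-x_0)),\qquad R\in O(n),\quad x_0\in\R^n,
\]
for a single profile $\theta_*$ as in \eqref{eq:hedgehog}, which is smooth and satisfies $\theta_*'<0$ on $(0,\infty)$.
\end{theorem}

\noindent Existence and symmetry hold for a much larger class of energies, see Theorem \ref{thm:general}. The Skyrme term does not belong to that class, but it can be included when the symmetric term dominates.

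\begin{theorem}\label{thm:skyrme}
There is $\gamma_0>0$ with the following property. If $\gamma\ge\gamma_0$ and $0\le m^2\le(\gamma_0\gamma)^{-1}$, then $\mathcal E_{\gamma,m}$ attains its minimum among all continuous maps $u:\R^3\to\Sp^3$ with $u(\infty)=\e$ and $\deg u\neq0$. The minimizers are exactly the maps $u_\theta(R(\cdot-x_0))$ with $R\in O(3)$ and $x_0\in\R^3$, for a single hedgehog $u_\theta$.
\end{theorem}

The proofs rest on two observations. First, a map of non-zero degree has mean zero on some round sphere in $\R^n$. Second, the lengths of its means over the concentric spheres define a hedgehog profile, and the vanishing of one mean allows this profile to pass from one hemisphere to the other. Poincar\'e's inequality on spheres and Jensen's inequality then show that the hedgehog has no more energy than the original map. This reduces Theorem \ref{thm:main} to a one-dimensional problem, which we solve by a calibration. Theorem \ref{thm:skyrme} follows from a linearized form of the same argument and a compactness argument.

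Several ingredients have precedents. The relation between the degree and the vanishing of local averages underlies \cite{BN,BBM}, and the use of a topological argument to make a mean vanish before applying a spectral inequality goes back to Hersch \cite{Her}. Quadratic averages over spheres were used to symmetrize Ginzburg--Landau energies with prescribed boundary data in \cite{LL,INN}. Our one-dimensional calibration follows \cite{DMSS} in expressing the slope of the profile as a function of its value, and the treatment of the second variation uses the Hardy decomposition as in \cite{INSZ}.

\begin{remark}\label{rem:short}
Theorem \ref{thm:skyrme} falls short of Skyrme's original problem. The constant $\gamma_0$ is not explicit, and large positive $\gamma$ is not the range used in nuclear phenomenology. There is a concrete obstruction at $\gamma=0$. Let $\chi\in C_c^\infty(\R^3)$ equal $\pi x_3$ on the unit sphere. The map $(\sin\chi,0,0,\cos\chi)$ has mean zero on this sphere and vanishing Skyrme term, so its energy $\mathcal E_{0,0}$ can be made arbitrarily small by scaling. A proof for $\gamma=0$ must therefore draw more information from the degree than one vanishing mean.
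\end{remark}

\section{Setup and strategy}\label{sec:setup}

Throughout, $n\ge3$, $p>n$ and $\e=e_{n+1}$. We work in the classes
\begin{align*}
 \A&:=\big\{u\in C(\R^n;\Sp^n):\ \nabla u\in L^2\cap L^p,\ u(x)\to\e\text{ as }|x|\to\infty\big\},\\
 \A_*&:=\{u\in\A:\ \deg u\ne0\},
\end{align*}
where $\deg u$ is the Brouwer degree on the one-point compactification of $\R^n$. For $u\in\A$ we have the Sobolev and Morrey inequalities
\begin{align}\label{eq:SM}
 \|u-\e\|_{L^{2n/(n-2)}}\le C\|\nabla u\|_{L^2},\qquad |u(x)-u(y)|\le C\|\nabla u\|_{L^p}|x-y|^{1-n/p}.
\end{align}
Applied to differences, they show that strong convergence of gradients in $L^2\cap L^p$ implies uniform convergence in $\A$.

The class of radial profiles is
\[
 \Ar:=\{\theta\in C([0,\infty);[0,\pi]):\ \theta(0)=\pi,\ u_\theta\in\A\}.
\]
The corresponding hedgehogs are mutually homotopic, and we orient $\Sp^n$ so that they have degree one. We have $E(u_\theta)=|\Sp^{n-1}|\,I(\theta)$, where
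\begin{align}\label{eq:I}
 I(\theta):=\int_0^\infty\big(g_\theta+g_\theta^{p/2}\big)r^{n-1}\dd r,\qquad g_\theta:=|\theta'|^2+(n-1)\frac{\sin^2\theta}{r^2}.
\end{align}

The \emph{strain tensor} of $u$ is the positive semidefinite matrix $S_u:=(\partial_iu\cdot\partial_ju)_{i,j=1}^n$. We consider the energies
\[
 E_W(u):=\int_{\R^n}W(S_u)\dd x
\]
with densities of the following kind.

\begin{definition}\label{def:W}
A continuous function $W$ on the positive semidefinite $n\times n$ matrices is an \emph{admissible density} if there is $c>0$ such that for all $S,S'\ge0$:
\begin{enumerate}[1)]
\item $W$ is convex, and $W(R^TSR)=W(S)$ for all $R\in O(n)$;
\item $W(S+S')\ge W(S)+c\tr S'$;
\item $c(\tr S)^{p/2}\le W(S)\le c^{-1}\big(\tr S+(\tr S)^{p/2}\big)$.
\end{enumerate}
\end{definition}

\noindent Examples are $\tr S+\alpha(\tr S)^{p/2}+\beta\tr(S^{p/2})$ with $\alpha,\beta\ge0$ and $\alpha+\beta>0$. The general symmetry result is a P\'olya--Szeg\H o principle that keeps the degree non-zero.

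\begin{theorem}\label{thm:general}
For every $u\in\A_*$ there is a non-increasing $\theta\in\Ar$ such that
\[
 E_W(u_\theta)\le E_W(u)\qquad\text{for every admissible density }W.
\]
If equality holds for one such $W$, then $u=u_\theta(R(\cdot-x_0))$ for some $R\in O(n)$ and $x_0\in\R^n$. Moreover, each $E_W$ attains its minimum over $\A_*$, and all its minimizers are of this form.
\end{theorem}

\begin{remark}
Optimizing over dilations turns Theorem \ref{thm:main} into the sharp inequality
\[
 \|\nabla u\|_{L^2}^{2(p-n)}\|\nabla u\|_{L^p}^{p(n-2)}\ge\|\nabla u_{\theta_*}\|_{L^2}^{2(p-n)}\|\nabla u_{\theta_*}\|_{L^p}^{p(n-2)},\qquad u\in\A_*,
\]
with equality exactly for the compositions of $u_{\theta_*}$ with similarities of $\R^n$.
\end{remark}

\subsection{Spherical means and the degree}

We write $\langle\,\cdot\,\rangle$ for the average over $\omega\in\Sp^{n-1}$, and $\|f\|:=\langle|f|^2\rangle^{1/2}$ for functions $f$ on $\Sp^{n-1}$. Since the problem is translation invariant, any symmetrization must first select a center. We use the following notion.

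\begin{definition}
For $u\in\A$, let $\bar u(x,r):=\langle u(x+r\omega)\rangle$. We say that $u$ is \emph{balanced} on $\partial B_{r_0}(x_0)$ if $\bar u(x_0,r_0)=0$.
\end{definition}

This imposes $n+1$ conditions on the $n+1$ parameters of a sphere. The degree guarantees a solution.

\begin{proposition}\label{prop:balance}
Every $u\in\A_*$ is balanced on some sphere of positive radius.
\end{proposition}

\begin{proof}
The function $\bar u$ is continuous on $\R^n\times[0,\infty)$, and $\bar u(\cdot,0)=u$ has unit length. For any fixed ball $B$, the fraction of $\partial B_r(x)$ that lies in $B$ tends to zero as $|x|+r\to\infty$. Hence $\bar u(x,r)\to\e$ in this limit. If $\bar u$ had no zero, then $\bar u/|\bar u|$ would extend continuously to $(\R^n\cup\{\infty\})\times[0,\infty]$. This would be a homotopy from $u$ to a constant, contradicting $\deg u\ne0$.
\end{proof}

\subsection{Outline of the paper}

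Section \ref{sec:symm} constructs the symmetrization and proves Theorem \ref{thm:general}. Section \ref{sec:radial} treats the regularity of minimizing profiles for \eqref{eq:E}. In Section \ref{sec:calib} we build a calibration for them, and in Section \ref{sec:bound} we verify the sign condition that it requires. Section \ref{sec:second} studies the second variation in three dimensions. Theorems \ref{thm:main} and \ref{thm:skyrme} are proved in Section \ref{sec:proofs}. Within each section the statements come first and their proofs follow.

\section{Symmetrization by spherical means}\label{sec:symm}

In polar coordinates $x=r\omega$, we split a map into its mean and its oscillation,
\[
 \bar u(r):=\bar u(0,r),\qquad \tilde u(r,\omega):=u(r\omega)-\bar u(r).
\]
The first non-zero eigenvalue of the Laplacian on $\Sp^{n-1}$ is $n-1$, so that
\begin{align}\label{eq:Poincare}
 \|\nabla_\omega u\|^2\ge(n-1)\|\tilde u\|^2,
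\end{align}
with equality exactly when $\tilde u$ is linear in $\omega$.

For $u\in\A$, the constraint $|u|=1$ gives $|\bar u|^2+\|\tilde u\|^2=1$. We may thus define $\phi(r)\in[0,\pi/2]$ by
\[
 |\bar u|=\cos\phi,\qquad\|\tilde u\|=\sin\phi .
\]
This function is continuous and vanishes at $0$ and at $\infty$. If $u$ is balanced on $\partial B_{r_0}(0)$, then $\phi(r_0)=\pi/2$. We can then reflect the inner part of $\phi$ without creating a jump. Making the result monotone at the same time, we set
\begin{align}\label{eq:theta}
 \theta(r):=\begin{cases}\pi-\min_{[r,r_0]}\phi&\text{if }r\le r_0,\\[2pt] \min_{[r_0,r]}\phi&\text{if }r\ge r_0.\end{cases}
\end{align}

\begin{lemma}\label{lem:profile}
Let $u\in\A$ be balanced on $\partial B_{r_0}(0)$. Then $\theta$ is a non-increasing element of $\Ar$ with $\theta(r_0)=\pi/2$, and for almost all $r>0$
\begin{align}\label{eq:two}
 |\theta'|^2\le\|\partial_ru\|^2,\qquad(n-1)\sin^2\theta\le\|\nabla_\omega u\|^2 .
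\end{align}
If both are equalities almost everywhere and $\deg u\ne0$, then $u=u_\theta(R\,\cdot)$ for some $R\in O(n)$.
\end{lemma}

Since \eqref{eq:two} controls the radial and the tangential derivatives separately on each sphere, it can be combined with any admissible density.

\begin{proposition}\label{prop:symm}
In the setting of Lemma \ref{lem:profile}, every admissible density satisfies
\begin{align}\label{eq:symm}
 E_W(u)-E_W(u_\theta)\ge c\int_{\R^n}\big(|\nabla u|^2-|\nabla u_\theta|^2\big)\dd x\ge0 .
\end{align}
\end{proposition}

Centering at a balanced sphere also provides compactness.

\begin{lemma}\label{lem:compact}
Let $u_k\in\A$ be balanced on $\partial B_{r_k}(0)$, with $\nabla u_k$ bounded in $L^2\cap L^p$. Then a subsequence converges locally uniformly, with weakly convergent gradients, to a map $u\in\A$ that is balanced on some sphere. Along this subsequence, $E_W(u)\le\liminf_kE_W(u_k)$ for every admissible density.
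\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:profile}]
The curve $r\mapsto u(r\,\cdot)\in L^2(\Sp^{n-1};\R^{n+1})$ is locally absolutely continuous on $(0,\infty)$. Hence so are $|\bar u|$, $\|\tilde u\|$ and $\phi$. By \eqref{eq:theta} we have $|\theta(r)-\theta(s)|\le\int_r^s|\phi'|$ for $0<r<s$. Therefore, almost everywhere,
\begin{align}\label{eq:chain}
 |\theta'|^2\le|\phi'|^2=\Big(\frac{\mathrm d}{\mathrm dr}|\bar u|\Big)^2+\Big(\frac{\mathrm d}{\mathrm dr}\|\tilde u\|\Big)^2\le|\bar u'|^2+\|\partial_r\tilde u\|^2=\|\partial_ru\|^2 .
\end{align}
Furthermore, $\sin\theta\le\sin\phi=\|\tilde u\|$, so \eqref{eq:Poincare} gives the second inequality in \eqref{eq:two}. It follows that $g_\theta\le\langle|\nabla u|^2\rangle$ and $g_\theta^{p/2}\le\langle|\nabla u|^p\rangle$. As $\theta(0)=\pi$ and $\theta(\infty)=0$, we get $\theta\in\Ar$.

Suppose now that equality holds. Then $\|\tilde u\|=\sin\theta$ for all $r$, and $\tilde u$ is linear in $\omega$. On the open interval $J:=\{0<\theta<\pi\}$, which contains $r_0$, put $y:=\tilde u/\sin\theta$. Since $\|y\|=1$, we have
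\[
 \|\partial_r\tilde u\|^2=\Big(\frac{\mathrm d}{\mathrm dr}\|\tilde u\|\Big)^2+\sin^2\theta\,\|\partial_ry\|^2 .
\]
Equality in \eqref{eq:chain} thus forces $y=M\omega$ for a fixed linear map $M:\R^n\to\R^{n+1}$. At $r=r_0$ we have $u=M\omega$, so $M$ is an isometry. For $r\in J$, the odd part in $\omega$ of the identity $|u|^2=1$ shows that $\bar u(r)$ is orthogonal to the range of $M$. On each component of the complement of $J$, the profile $\theta$ is constant, and so is $u$ by equality in \eqref{eq:two}. By continuity,
\[
 u(r\omega)=\sin\theta(r)\,M\omega+\beta(r)\,\mathbf n\qquad\text{for all }r\ge0,
\]
where $\mathbf n$ is a unit normal to the range of $M$ and $\beta$ is continuous with $|\beta|=|\cos\theta|$.

Choose the sign of $\mathbf n$ so that $\beta(\infty)=1$. Then $\mathbf n=\e$, and $M\omega=(R\omega,0)$ with $R\in O(n)$. We have $\beta=\cos\theta$ on the interval $\{\theta\le\pi/2\}$, and $\beta=\pm\cos\theta$ with a fixed sign on the interval $\{\theta>\pi/2\}$. The minus sign would confine $u$ to a closed hemisphere, which is impossible if $\deg u\ne0$.
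\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:symm}]
For almost every $r$, consider the average
\[
 \bar S(r):=\int_{O(n)}R^TS_u(rRe_1)R\dd R
\]
with respect to the Haar probability measure. This matrix commutes with every orthogonal matrix that fixes $e_1$. Computing its first entry and its trace, we find
\[
 \bar S(r)=\diag\Big(\|\partial_ru\|^2,\frac{\|\nabla_\omega u\|^2}{(n-1)r^2},\dots,\frac{\|\nabla_\omega u\|^2}{(n-1)r^2}\Big).
\]
By \eqref{eq:two}, we have $\bar S(r)\ge D(r):=\diag(|\theta'|^2,r^{-2}\sin^2\theta,\dots,r^{-2}\sin^2\theta)$, and $D(r)$ is conjugate to the strain tensor of $u_\theta$ on $\partial B_r(0)$. Jensen's inequality and Definition \ref{def:W} give
\[
 \langle W(S_u)\rangle\ge W(\bar S)\ge W(D)+c\tr(\bar S-D).
\]
Integration in $r$ yields \eqref{eq:symm}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:compact}]
Let $\theta_k$ be the profile \eqref{eq:theta} of $u_k$. By Proposition \ref{prop:symm}, the energies $E(u_{\theta_k})$ are bounded. We have $|u_{\theta_k}-\e|\ge\sqrt2$ in $B_{r_k}(0)$ and $|u_{\theta_k}(r_k\omega)-u_{\theta_k}(0)|=\sqrt2$. Hence \eqref{eq:SM} bounds $r_k$ away from $\infty$ and from $0$.

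By \eqref{eq:SM} again, along a subsequence we have $r_k\to r_0>0$ and $u_k\to u$ locally uniformly, with weakly convergent gradients. The difference $u-\e$ is uniformly continuous and lies in $L^{2n/(n-2)}$, so $u\in\A$. Clearly $u$ is balanced on $\partial B_{r_0}(0)$. Finally, $F\mapsto F^TF$ is convex for the order of symmetric matrices, and $W$ is convex and increasing. Thus $F\mapsto W(F^TF)$ is convex, which gives lower semicontinuity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
By Proposition \ref{prop:balance}, we may translate $u$ so that it is balanced on a sphere centered at the origin. The inequality is then Proposition \ref{prop:symm}. If it is an equality, then \eqref{eq:symm} forces equality in \eqref{eq:two}, and Lemma \ref{lem:profile} identifies $u$.

For existence, center a minimizing sequence in the same way. Lemma \ref{lem:compact} gives a balanced limit whose energy is at most $\inf_{\A_*}E_W$. By Proposition \ref{prop:symm}, its symmetrization has no more energy, and it belongs to $\A_*$. It is therefore a minimizer. Every minimizer realizes the case of equality.
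\end{proof}

\section{Radial profiles}\label{sec:radial}

From now on we consider the energy \eqref{eq:E}. We call $\theta_*\in\Ar$ a \emph{minimizing profile} if it is non-increasing and $u_*:=u_{\theta_*}$ minimizes $E$ over $\A_*$. Such a profile exists by Theorem \ref{thm:general}. We fix one and write
\[
 g:=g_{\theta_*},\qquad a:=1+\frac p2\,g^{p/2-1}.
\]

\begin{lemma}\label{lem:reg}
A minimizing profile is smooth on $(0,\infty)$, where it satisfies $\theta_*'<0$ and
\begin{align}\label{eq:EL}
 a\tau+a'\theta_*'=0,\qquad\tau:=\theta_*''+\frac{n-1}r\theta_*'-\frac{n-1}{r^2}\sin\theta_*\cos\theta_* .
\end{align}
In particular, it has a smooth inverse $\rho_*:(0,\pi)\to(0,\infty)$.
\end{lemma}

\begin{proof}
For $\zeta\in C_c^\infty(0,\infty)$, the map $u_{\theta_*+\zeta}$ belongs to $\A_*$. So $\theta_*$ is a weak solution of the Euler--Lagrange equation of \eqref{eq:I}, namely
\begin{align}\label{eq:ELdiv}
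 (r^{n-1}a\theta_*')'=(n-1)r^{n-3}a\sin\theta_*\cos\theta_* .
\end{align}
Since $p>3$, the integrand in \eqref{eq:I} is a $C^3$ function of $(r,\theta,\theta')$ for $r>0$, and its second derivative in $\theta'$ is at least $2r^{n-1}$. By \eqref{eq:ELdiv}, the momentum $r^{n-1}a\theta_*'$ is continuous. Solving for $\theta_*'$ shows that $\theta_*\in C^1$, and repeating this gives $\theta_*\in C^2$. The equation can then be written as \eqref{eq:EL}, and also as $\theta_*''=\Phi(r,\theta_*,\theta_*')$ with $\Phi\in C^1$.

Suppose that $\theta_*'(r_1)=0$ for some $r_1>0$. As $\theta_*'\le0$, we have $\theta_*''(r_1)=0$, and \eqref{eq:EL} gives $\theta_*(r_1)\in\{0,\pi/2,\pi\}$. These constants are solutions, so $\theta_*$ would be constant by uniqueness for the initial value problem. Hence $\theta_*'<0$. In particular $g>0$, so $\Phi$ is smooth along the solution, and $\theta_*$ is smooth.
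\end{proof}

\section{Building a calibration for radial minimizers}\label{sec:calib}

The functional $I$ is not convex, so uniqueness of the profile requires an argument. We compare the scale-free slope $r\theta'$ of a competitor with that of $\theta_*$ at the radius where $\theta_*$ takes the same value. For $\theta\in(0,\pi)$, let
\[
 q(\theta):=-\rho_*(\theta)\,\theta_*'(\rho_*(\theta))>0,\qquad N(\theta):=q^2(\theta)+(n-1)\sin^2\theta,
\]
so that $r^2g=N(\theta_*)$. For each of the two exponents $j\in\{2,p\}$, we define functions of $\theta$ by
\begin{align}\label{eq:Hk}
 H_j:=jN^{j/2-1}q^2-N^{j/2},\qquad k_j:=jN^{j/2-1}q-\frac{H_j'}{n-j}.
\end{align}
The Euler--Lagrange equation expresses both $k_2$ and $k_p$ through the single function
\[
 \kappa(\theta):=-2\rho_*^n(\theta)\,\tau(\rho_*(\theta)).
\]

\begin{lemma}\label{lem:k}
For $j\in\{2,p\}$ we have $k_j=\kappa\,\rho_*^{j-n}/|n-j|$ on $(0,\pi)$.
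\end{lemma}

To state the resulting lower bound, we put
\[
 \Psi(r,\theta):=\sum_{j\in\{2,p\}}\frac{r^{n-j}H_j(\theta)}{n-j},\qquad G(t):=\frac{t^{n-2}-1}{n-2}+\frac{t^{n-p}-1}{p-n},\qquad c_0:=\frac1{n-2}+\frac1{p-n}.
\]
Since $G'(t)=t^{n-3}-t^{n-p-1}$, the function $G$ is positive on $(0,\infty)$ except for its zero at $t=1$, where $G''(1)=p-2$.

\begin{lemma}\label{lem:pointwise}
For every $\theta\in C^1((0,\infty);(0,\pi))$ we have
\begin{align}\label{eq:pointwise}
 r^{n-1}\big(g_\theta+g_\theta^{p/2}\big)\ge-\frac{\mathrm d}{\mathrm dr}\Psi(r,\theta)-c_0\kappa(\theta)\theta'-\kappa(\theta)\,G\Big(\frac r{\rho_*(\theta)}\Big)\theta',
\end{align}
with equality for $\theta=\theta_*$.
\end{lemma}

The first two terms on the right are null Lagrangians. The last one vanishes for $\theta_*$, and it is non-negative for decreasing profiles provided that $\kappa>0$.

\begin{proof}[Proof of Lemma \ref{lem:k}]
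Write $B(\theta):=N^{j/2-1}(\theta)$ and $b_j(r):=g^{j/2-1}(r)=r^{2-j}B(\theta_*(r))$. From $r\theta_*'=-q(\theta_*)$ we get, at $\theta=\theta_*(r)$,
\[
 r^2\tau=qq'-(n-2)q-(n-1)\sin\theta\cos\theta,\qquad r^jb_j'\theta_*'=(j-2)Bq+B'q^2 .
\]
On the other hand, differentiating \eqref{eq:Hk} gives
\[
 H_j'=j\big[B'q^2+B\big(qq'-(n-1)\sin\theta\cos\theta\big)\big].
\]
Combining these identities, we find
\begin{align}\label{eq:kj}
 jr^j(b_j\tau+b_j'\theta_*')=H_j'-(n-j)jBq=-(n-j)k_j .
\end{align}
For $j=2$ the left-hand side is $2r^2\tau$. For $j=p$ it is $-2r^p\tau$, by \eqref{eq:EL}. This is the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:pointwise}]
The function $\xi\mapsto(\xi^2+(n-1)\sin^2\theta)^{j/2}$ lies above its tangent at $\xi=-q(\theta)$. Taking $\xi=r\theta'$, we obtain
\[
 r^jg_\theta^{j/2}\ge N^{j/2}-jN^{j/2-1}q\,(r\theta'+q)=-H_j-jN^{j/2-1}q\,r\theta',
\]
with equality for $\theta_*$. After multiplication by $r^{n-1-j}$, this reads
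\[
 r^{n-1}g_\theta^{j/2}\ge-\frac{\mathrm d}{\mathrm dr}\Big(\frac{r^{n-j}H_j(\theta)}{n-j}\Big)-r^{n-j}k_j(\theta)\theta' .
\]
It remains to sum over $j\in\{2,p\}$ and to insert Lemma \ref{lem:k}.
\end{proof}

\section{The calibration bound $\kappa>0$}\label{sec:bound}

The sign of $\kappa$ comes from the fact that the energy density of $u_*$ decreases with the radius. The same sign controls the boundary terms produced by $\Psi$, so no asymptotic expansion of the profile is needed.

\begin{lemma}\label{lem:sign}
We have $\kappa>0$ and $q(\theta)\le C\sin\theta$ on $(0,\pi)$.
\end{lemma}

\begin{proposition}\label{prop:calib}
If $\theta\in\Ar\cap C^1(0,\infty)$ and $\theta'<0$ on $(0,\infty)$, then
\begin{align}\label{eq:calib}
 I(\theta)-I(\theta_*)\ge\int_0^\infty\kappa(\theta)\,G\Big(\frac r{\rho_*(\theta)}\Big)|\theta'|\dd r .
\end{align}
\end{proposition}

\begin{proof}[Proof of Lemma \ref{lem:sign}]
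\textit{Step 1: The sign of $\kappa$.}
Differentiating $g$ and expressing $\theta_*''$ through $\tau$ gives
\[
 \frac12g'=\theta_*'\tau-\frac{n-1}r\Big[\Big(\theta_*'-\frac{\sin\theta_*\cos\theta_*}r\Big)^2+\frac{\sin^4\theta_*}{r^2}\Big]<\theta_*'\tau .
\]
By \eqref{eq:EL}, we have $\tau=-bg'\theta_*'$ with $b:=\frac{p(p-2)}{4a}g^{p/2-2}>0$. Therefore $(\frac12+b|\theta_*'|^2)g'<0$. Thus $g'<0$, which implies $\tau<0$ and $\kappa>0$. By Lemma \ref{lem:k}, both $k_2$ and $k_p$ are positive.

\textit{Step 2: Behavior as $\theta\to0$.}
Finiteness of $I(\theta_*)$ gives $\int_1^\infty N(\theta_*)\dd r/r<\infty$. Hence $N\to0$ along a sequence $\theta\to0$. Since $|\mathrm d\theta|=q\dd r/r$, it also follows that $q$ is integrable near $0$. The inequality $k_2>0$ says that $H_2'<2(n-2)q$, where $H_2=q^2-(n-1)\sin^2\theta$. Integrating from the points of that sequence, we get
\[
 q^2(\theta)\le(n-1)\theta^2+2(n-2)\int_0^\theta q .
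\]
So $M:=\sup_{(0,\theta]}q$ is finite and satisfies $M^2\le(n-1)\theta^2+2(n-2)\theta M$. Thus $M\le C\theta$.

\textit{Step 3: Behavior as $\theta\to\pi$.}
As $p>n$, we have $\int_0^1N^{p/2}(\theta_*)\dd r/r<\infty$. Hence $N\to0$ along a sequence $\theta\to\pi$, and $N^{p/2-1}q$ is integrable near $\pi$. The inequality $k_p>0$ says that $-H_p'<p(p-n)N^{p/2-1}q$. Moreover, Young's inequality gives
\[
 H_p=N^{p/2-1}\big((p-1)N-p(n-1)\sin^2\theta\big)\ge N^{p/2}-C\sin^p\theta .
\]
Consequently,
\[
 N^{p/2}(\theta)\le C(\pi-\theta)^p+C\int_\theta^\pi N^{p/2-1}q .
\]
So $M:=\sup_{[\theta,\pi)}\sqrt N$ is finite and satisfies $M^p\le C(\pi-\theta)^p+C(\pi-\theta)M^{p-1}$. Thus $q(\theta)\le M\le C(\pi-\theta)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:calib}]
By Lemma \ref{lem:sign}, we have
\[
 |\Psi(r,\theta(r))|\le C\big(r^{n-2}\sin^2\theta(r)+r^{n-p}\sin^p\theta(r)\big).
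\]
The right-hand side is integrable with respect to $\mathrm dr/r$, because $I(\theta)<\infty$. It therefore tends to zero along suitable sequences $r\to0$ and $r\to\infty$. Integrating \eqref{eq:pointwise} between such radii shows that $I(\theta)$ is at least $c_0\int_0^\pi\kappa$ plus the right-hand side of \eqref{eq:calib}. For $\theta_*$, the same computation gives $I(\theta_*)=c_0\int_0^\pi\kappa$.
\end{proof}

\section{The second variation}\label{sec:second}

In this section $n=3$ and $p=4$, so that $a=1+2g$. Let $r_*:=\rho_*(\pi/2)$, let $\Pi:\R^4\to\R^3$ be the projection onto the first three components, and write $\hat R:=\diag(R,1)$ for $R\in O(3)$. We call the maps $\hat R\,u(R'(\cdot-x_0))$ with $R,R'\in O(3)$ and $x_0\in\R^3$ \emph{equivalent} to $u$. To remove this freedom, we say that $v:\R^3\to\R^4$ is \emph{normalized} if
\[
 \Pi\bar v(r_*)=0\qquad\text{and}\qquad\mathcal M(v):=\langle\Pi v(r_*\omega)\otimes\omega\rangle\ \text{ is symmetric}.
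\]
The map $u_*$ is normalized, with $\mathcal M(u_*)=\frac13\mathrm{Id}$. Both this linear condition and the sets
\[
 \mathcal U_\delta:=\{u\in\A:\ \|\nabla(u-u_*)\|_{L^2}+\|\nabla(u-u_*)\|_{L^4}\le\delta\}
\]
are preserved by the transformations $(R\star v)(x):=\hat R^Tv(Rx)$. The fields fixed by all these transformations are those of the form $(\alpha(r)\omega,\beta(r))$.

\begin{lemma}\label{lem:near}
For every $\delta>0$ there is $\eta>0$ such that every $u\in\A_*$ with $E(u)\le E(u_*)+\eta$ is equivalent to a normalized map in $\mathcal U_\delta$.
\end{lemma}

The second variation of $E$ at $u_*$ is
\[
 Q(v):=Q_0(v)+4\int_{\R^3}(\nabla u_*:\nabla v)^2\dd x,\qquad Q_0(v):=\int_{\R^3}a\big(|\nabla v|^2-g|v|^2\big)\dd x .
\]
It is a continuous quadratic form on
\[
 \mathcal H:=\Big\{v\in L^6(\R^3;\R^4):\ v\cdot u_*=0,\ \int_{\R^3}a\big(|\nabla v|^2+g|v|^2\big)\dd x<\infty\Big\}.
\]

\begin{proposition}\label{prop:nondeg}
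We have $Q(v)>0$ for every normalized $v\in\mathcal H\setminus\{0\}$.
\end{proposition}

\begin{proof}[Proof of Lemma \ref{lem:near}]
It suffices to show that every minimizing sequence $u_k\in\A_*$ has a subsequence that is equivalent to a normalized sequence converging strongly to $u_*$. Center each $u_k$ at a balanced sphere and let $u$ be a limit as in Lemma \ref{lem:compact}. Proposition \ref{prop:symm} gives $E(u)\ge E(u_*)$, so $E(u_k)\to E(u)$. Both $\|\nabla u_k\|_{L^2}$ and $\|\nabla u_k\|_{L^4}$ then converge to the norms of $\nabla u$. Hence the gradients converge strongly and the maps converge uniformly, and $u$ is a minimizer in $\A_*$. By Theorem \ref{thm:general}, Lemma \ref{lem:reg} and Proposition \ref{prop:calib}, it is equivalent to $u_*$. We may assume that $u=u_*$.

The map $x\mapsto\Pi\bar u_*(x,r_*)$ is smooth near $0$ and vanishes there. Its derivative at $0$ is
\[
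 r_*^{-1}\langle\mathrm{Id}-\omega\otimes\omega\rangle=\tfrac2{3r_*}\mathrm{Id}.
\]
By uniform convergence and the stability of the Brouwer degree, there are $x_k\to0$ with $\Pi\bar u_k(x_k,r_*)=0$. We translate by $x_k$. Since $\mathcal M(u_k)\to\frac13\mathrm{Id}$, the polar decomposition gives rotations $R_k\to\mathrm{Id}$ for which $R_k^T\mathcal M(u_k)$ is symmetric. The maps $\hat R_k^Tu_k$ are normalized and converge strongly to $u_*$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nondeg}]
Let $v_{\mathrm r}$ be the average of $R\star v$ over $O(3)$, and let $w:=v-v_{\mathrm r}$. Both fields are normalized and belong to $\mathcal H$. Since $Q$ is invariant under $\star$, we have $Q(v)=Q(v_{\mathrm r})+Q(w)$. We show that each term is positive unless its argument vanishes.

\textit{Step 1: The radial part.}
Tangency gives $v_{\mathrm r}=\zeta(r)(\omega\cos\theta_*,-\sin\theta_*)$ for a scalar function $\zeta$. Suppose first that $\zeta\in C_c^\infty(0,\infty)$. Expanding \eqref{eq:I}, we find
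\[
 4\pi\big(I(\theta_*+t\zeta)-I(\theta_*)\big)=t^2Q(v_{\mathrm r})+o(t^2).
\]
For small $t$, Proposition \ref{prop:calib} applies to $\theta_*+t\zeta$, and $r/\rho_*(\theta_*+t\zeta)=1+t\zeta/q(\theta_*)+O(t^2)$. Since $G''(1)=2$, we obtain
\begin{align}\label{eq:radialQ}
 Q(v_{\mathrm r})\ge4\pi\int_0^\infty\frac{\kappa(\theta_*)}{q^2(\theta_*)}\,\zeta^2|\theta_*'|\dd r .
\end{align}
In general, $|\nabla v_{\mathrm r}|^2\ge2r^{-2}\zeta^2\cos^2\theta_*$, so $a\zeta^2/|x|^2$ is integrable near the origin and near infinity. Cutting off on dyadic annuli and mollifying therefore approximates $v_{\mathrm r}$ in $\mathcal H$, and \eqref{eq:radialQ} persists by Fatou's lemma. Thus $Q(v_{\mathrm r})>0$ unless $v_{\mathrm r}=0$.

\textit{Step 2: The remaining part is non-negative.}
The fourth component of $\bar w$ vanishes identically, so the normalization gives $\bar w(r_*)=0$. By \eqref{eq:ELdiv}, the pairs $(\ell,\psi)=(0,\cos\theta_*)$ and $(\ell,\psi)=(2,\sin\theta_*)$ solve
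\[
 -(ar^2\psi')'+\ell a\psi=agr^2\psi .
\]
Hence, wherever $\psi\ne0$, a function $y(r)$ with values in a Hilbert space satisfies
\begin{align}\label{eq:Picone}
 ar^2|y'|^2+\ell a|y|^2-agr^2|y|^2=ar^2\psi^2\Big|\Big(\frac y\psi\Big)'\Big|^2+\Big(ar^2\frac{\psi'}\psi|y|^2\Big)' .
\end{align}
We use this with $y=\tilde w$ and $\psi=\sin\theta_*$ on $(0,\infty)$, and with $y=\bar w$ and $\psi=\cos\theta_*$ on $(0,r_*)$ and $(r_*,\infty)$.

In the first case, Lemma \ref{lem:sign} bounds the boundary term by $Car\|\tilde w\|^2$. In the second case, near $0$ and $\infty$ it is bounded by $Cagr^3|\bar w|^2$. Both bounds are integrable with respect to $\mathrm dr/r$, by \eqref{eq:Poincare} and $w\in\mathcal H$. So the boundary terms vanish along suitable sequences. At $r_*$, the function $\cos\theta_*$ has a simple zero and $|\bar w(r)|^2=o(|r-r_*|)$, so there is no contribution either. We arrive at
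\begin{align}\label{eq:Q0}
 \frac{Q_0(w)}{4\pi}=\int_0^\infty a\Big[r^2\cos^2\theta_*\Big|\Big(\frac{\bar w}{\cos\theta_*}\Big)'\Big|^2+r^2\sin^2\theta_*\Big\|\partial_r\frac{\tilde w}{\sin\theta_*}\Big\|^2+\|\nabla_\omega w\|^2-2\|\tilde w\|^2\Big]\dd r .
\end{align}
By \eqref{eq:Poincare}, it follows that $Q(w)\ge Q_0(w)\ge0$.

\textit{Step 3: The case of equality.}
If $Q(w)=0$, then \eqref{eq:Q0} gives
\[
 w=\xi_\pm\cos\theta_*+\sin\theta_*\,M\omega\qquad\text{for }\pm(r-r_*)>0,
\]
with $\xi_\pm\in\R^4$ and a linear map $M:\R^3\to\R^4$. Since $w\in L^6$, we have $\xi_+=0$. For $r>r_*$, the even and odd parts in $\omega$ of $w\cdot u_*=0$ give $\omega\cdot\Pi M\omega=0$ and $\e\cdot M\omega=0$. Thus $\Pi M$ is antisymmetric. It is also symmetric, being equal to $3\mathcal M(w)$. Hence $M=0$. Finally, $\xi_-\cdot u_*=0$ in $B_{r_*}(0)$ implies $\xi_-=0$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

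\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:general}, the minimum is attained, and every minimizer has the form $u_\theta(R(\cdot-x_0))$ with a minimizing profile $\theta$. By Lemma \ref{lem:reg}, this profile is smooth with $\theta'<0$. Since $I(\theta)=I(\theta_*)$, Proposition \ref{prop:calib} and $\kappa>0$ give $\rho_*(\theta(r))=r$ for all $r>0$, that is, $\theta=\theta_*$. Conversely, rigid motions preserve $E$ and $|\deg u|$.
\end{proof}

For Theorem \ref{thm:skyrme}, we show that the perturbed energy has only one normalized minimizer near $u_*$. This minimizer must then be fixed by the transformations $\star$. We have no pointwise gradient bounds at our disposal, and we use a Caccioppoli inequality in their place.

\begin{proof}[Proof of Theorem \ref{thm:skyrme}]
We keep the notation of Section \ref{sec:second}. Rescaling lengths by $\sqrt\gamma$ turns $\gamma^{-1/2}\mathcal E_{\gamma,m}$ into
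\[
 E^{\eps,\mu}(u):=\int_{\R^3}\big(f_\eps(\nabla u)+\mu|u-\e|^2\big)\dd x,\qquad f_\eps(F):=|F|^2+|F|^4+\frac\eps2\big(|F|^4-|F^TF|^2\big),
\]
with $\eps=1/\gamma$ and $\mu=\gamma m^2$. We must treat all sufficiently small $\eps,\mu\ge0$. For small $\eps$ we have
\begin{align}\label{eq:convex}
 D^2f_\eps(F)\ge2(1+|F|^2)\,\mathrm{Id},\qquad|Df_\eps(F)|\le C(|F|+|F|^3).
\end{align}

We claim that there is $\delta_0>0$ such that, for $\eps,\mu\le\delta_0$, the set $\mathcal U_{\delta_0}$ contains at most one normalized minimizer of $E^{\eps,\mu}$ over $\A_*$. Suppose otherwise. Then there are $\eps_k,\mu_k\to0$ and distinct normalized minimizers $u_k$ and $u_k+w_k$ of $E^{\eps_k,\mu_k}$ that lie in $\mathcal U_{1/k}$. Put
\[
 t_k^2:=\int_{\R^3}(1+|\nabla u_k|^2)|\nabla w_k|^2\dd x>0,\qquad v_k:=\frac{w_k}{t_k}.
\]
The fields $v_k$ are bounded in $L^6$. Along a subsequence, we have $\nabla v_k\rightharpoonup\nabla v$ in $L^2$ and $v_k\to v$ in $L^2_{\mathrm{loc}}$, as well as $v_k\to v$, $\nabla u_k\to\nabla u_*$ and $\nabla w_k\to0$ almost everywhere. The limit $v$ is normalized by continuity of traces. Since $(2u_k+w_k)\cdot v_k=0$, it satisfies $v\cdot u_*=0$. In Steps 1--3 we show that $v$ contradicts Proposition \ref{prop:nondeg}.

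\textit{Step 1: The energy identity.}
Let $P_k:=Df_{\eps_k}(\nabla u_k)$ and $\nu_k:=\frac12P_k:\nabla u_k$. Then $\nu_k\ge|\nabla u_k|^2+2|\nabla u_k|^4$, and $\nu_k\to g+2g^2=ag$ in $L^1$. The columns of $P_k$ are linear combinations of the $\partial_iu_k$, and so they are orthogonal to $u_k$. The variations $(u_k+t\varphi)/|u_k+t\varphi|$ therefore give
\begin{align}\label{eq:ELk}
 \int_{\R^3}\big(P_k:\nabla\varphi+2\mu_k(u_k-\e)\cdot\varphi\big)\dd x=2\int_{\R^3}\big(\nu_k+\mu_k(1-u_k\cdot\e)\big)\,u_k\cdot\varphi\dd x
\end{align}
for all continuous $\varphi$ vanishing at infinity with $\nabla\varphi\in L^2\cap L^4$ and $\mu_k\varphi\in L^2$. We take $\varphi=w_k$ and use $u_k\cdot w_k=-\frac12|w_k|^2$. As the two minimizers have the same energy, Taylor's formula yields
\begin{align}\label{eq:identity}
 \int_{\R^3}A_k[\nabla v_k,\nabla v_k]\dd x=\int_{\R^3}(\nu_k-\mu_k\,u_k\cdot\e)|v_k|^2\dd x,
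\end{align}
where
\[
 A_k:=\int_0^1(1-s)D^2f_{\eps_k}(\nabla u_k+s\nabla w_k)\dd s .
\]
By \eqref{eq:convex} and the elementary bound $\int_0^1(1-s)|F+sF'|^2\dd s\ge c|F|^2$, we have $A_k\ge c(1+|\nabla u_k|^2)\mathrm{Id}$. The left-hand side of \eqref{eq:identity} is thus at least $c>0$.

\textit{Step 2: Absence of concentration.}
Fix $\delta\in(0,\frac14]$. Mollifying $u_*$ gives a smooth map $\xi$ with bounded gradient such that $|u_k-\xi|\le\delta$ for large $k$. For $L>0$, the function $\psi_k:=(|v_k|-L)_+$ has compact support. Testing \eqref{eq:ELk} with $(u_k-\xi)\psi_k^2$, we get
\[
 (2-2\delta)\int_{\R^3}\nu_k\psi_k^2\dd x\le\int_{\R^3}\big(C_\delta(1+|P_k|)\psi_k^2+2\delta|P_k|\psi_k|\nabla\psi_k|\big)\dd x .
\]
By \eqref{eq:convex}, we have $C_\delta|P_k|\le\frac14\nu_k+C_\delta'$ and $|P_k|^2\le C\nu_k(1+|\nabla u_k|^2)$. Young's inequality and $\psi_k^2\le L^{-4}|v_k|^6$ then give
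\[
 \int_{\R^3}\nu_k\psi_k^2\dd x\le C\delta^2\int_{\R^3}(1+|\nabla u_k|^2)|\nabla\psi_k|^2\dd x+C_\delta\int_{\R^3}\psi_k^2\dd x\le C\delta^2+C_\delta L^{-4}.
\]
Now $|v_k|^2\le\min\{|v_k|,2L\}^2+4\psi_k^2$, and the truncated term passes to the limit because $\nu_k\to ag$ in $L^1$. Hence $\int\nu_k|v_k|^2$ is bounded, and $\int ag|v|^2<\infty$ by Fatou's lemma. Letting $k\to\infty$, then $L\to\infty$, and then $\delta\to0$, we find $\limsup_k\int\nu_k|v_k|^2\le\int ag|v|^2$. For large $k$ we have $u_k\cdot\e\ge0$ outside $B_{2r_*}(0)$, and $\mu_k\to0$. Therefore
\begin{align}\label{eq:limsup}
 \limsup_{k\to\infty}\int_{\R^3}(\nu_k-\mu_k\,u_k\cdot\e)|v_k|^2\dd x\le\int_{\R^3}ag|v|^2\dd x<\infty .
\end{align}
In view of Step 1, this shows that $v\ne0$.

\textit{Step 3: Passage to the limit.}
The forms $A_k$ are non-negative and converge almost everywhere to $\frac12D^2f_0(\nabla u_*)$. By Egorov's theorem, $\R^3$ is exhausted up to a null set by sets on which this convergence is uniform and the limit is bounded. Weak lower semicontinuity on these sets gives
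\[
 \liminf_{k\to\infty}\int_{\R^3}A_k[\nabla v_k,\nabla v_k]\dd x\ge\int_{\R^3}\big(a|\nabla v|^2+4(\nabla u_*:\nabla v)^2\big)\dd x .
\]
Together with \eqref{eq:identity} and \eqref{eq:limsup}, this implies $v\in\mathcal H$ and $Q(v)\le0$. This contradicts Proposition \ref{prop:nondeg} and proves the claim. We decrease $\delta_0$, if necessary, so that all maps in $\mathcal U_{\delta_0}$ have degree one.

\textit{Step 4: Existence and uniqueness.}
Let $\eta$ be given by Lemma \ref{lem:near} for $\delta=\delta_0$. The profiles $\frac\pi{\pi-s}(\theta_*-s)_+$ have bounded support, and by dominated convergence their energies $I$ tend to $I(\theta_*)$ as $s\searrow0$. Testing with one of them, we see that
\[
 \inf_{\A_*}E^{\eps,\mu}<E(u_*)+\eta
\]
for all sufficiently small $\eps,\mu$. Since $E\le E^{\eps,\mu}$, Lemma \ref{lem:near} provides a minimizing sequence of normalized maps in $\mathcal U_{\delta_0}$. A subsequence converges locally uniformly, with weakly convergent gradients, to a normalized map $u\in\mathcal U_{\delta_0}\subset\A_*$. By \eqref{eq:convex} and Fatou's lemma, $u$ is a minimizer. By Lemma \ref{lem:near} and the claim, every minimizer is equivalent to $u$.

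\textit{Step 5: Symmetry.}
For every $R\in O(3)$, the map $R\star u$ is again a normalized minimizer in $\mathcal U_{\delta_0}$, so it equals $u$. Hence $u=(\alpha(r)\omega,\beta(r))$ with $\alpha^2+\beta^2=1$ and $\alpha(0)=0$. For small $\delta_0$, uniform closeness to $u_*$ gives $\beta(0)=-1$. Thus $\theta:=\arccos\beta$ belongs to $\Ar$, and $u_\theta=(|\alpha|\omega,\beta)$ has the same energy as $u$. So $u_\theta$ is a minimizer, and the minimizers are exactly the maps equivalent to it. Since $\hat Ru_\theta=u_\theta(R\,\cdot)$, these are the maps listed in the theorem.
\end{proof}

\end{document}
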